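\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bg}{\mathbf g}
\newcommand{\bb}{\mathbf b}
\newcommand{\Kerr}{\mathrm{Kerr}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title{Kerr Black Holes as Limits of Smooth Solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Kerr black hole, including the Schwarzschild and extreme ones, is a limit of smooth stationary spacetimes without horizons. The approximating spacetimes solve the equations for a metric, a dilaton, and a closed 3-form that are common to the type II and heterotic supergravities. They are geodesically complete, globally hyperbolic, and asymptotic to the product of 4-dimensional Minkowski space with a small flat torus. Outside any prescribed neighborhood of the horizon they converge to Kerr with all derivatives, uniformly up to infinity. The proof uses harmonic maps with prescribed singularities into $O(6,6)/O(6)\times O(6)$. The horizon rod is replaced by a long chain of axis rods whose singularities cancel on average, and the conical singularities are removed by a fixed point argument in the fluxes.
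\end{abstract}

\maketitle

\section{Introduction}

In four dimensions, the stationary axisymmetric vacuum equations amount to a harmonic map problem with singularities prescribed along an axis. This structure underlies the classical uniqueness theorems, as well as Weinstein's construction of solutions with several horizons \cite{Wei90,Wei96}. The regularity theory of these maps was developed by Li-Tian \cite{LT} and Weinstein, and was completed at degenerate horizons and at infinity by Han-Khuri-Weinstein-Xiong \cite{HKWX}. The latter authors have since shown that Kerr is the only regular asymptotically flat black hole in this class, whatever the number of horizons \cite{HKWX2}. Since a solution without horizons is flat, the exterior field in this theory always determines what lies at its center.

Whether this remains true in the presence of small extra dimensions is a basic question in supergravity. There, topology and flux can support mass without a horizon \cite{GW}, and the fuzzball proposal \cite{Mathur} has prompted a long search for smooth solutions that look like a given black hole down to the horizon scale. Many are known for supersymmetric black holes \cite{BW,Super}. Much less is known away from extremality. The solitons of Jejjala-Madden-Ross-Titchener \cite{JMRT} have charges outside the black hole range. The closest results that we know concern the Schwarzschild case. Bah, Heidmann, and Weck \cite{BH1,BHW} constructed smooth chains of Kaluza-Klein bubbles, some of them neutral and very compact. Bah-Heidmann \cite{BH2} obtained smooth solutions that approximate Schwarzschild dressed with a singular scalar field. Dulac-Heidmann \cite{DH} approximated Schwarzschild itself by chains of black holes with alternating charges, but these have horizons and are held apart by conical singularities. All of these works rely on explicit solutions; see \cite{CHP} for a recent method aimed at rotating ones. As far as we know, no nonextreme Kerr metric has been shown to be a limit of smooth horizonless solutions.

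In this paper we show that every Kerr metric is such a limit. We take from \cite{BH1,BH2,DH} the idea of placing a chain of small objects along the horizon rod. In place of explicit solutions we use harmonic maps with prescribed singularities, which were brought to higher dimensions by Khuri-Weinstein-Yamada \cite{KWY} and to supergravity by Alaee-Khuri-Kunduri \cite{AKK}. The main obstacle in that approach is to remove the conical singularities. Here they are removed by a topological argument, a strategy used by Li-Sun \cite{LS} for gravitational instantons. The result concerns the classical bosonic field equations. We make no claim about stability, flux quantization, or the counting of black hole entropy.

\section{Background and Statement of Results}\label{sec2}

The unknowns are a Lorentzian metric $\bg$, a function $\varphi$, and a closed 3-form $H$, satisfying
\begin{equation}\label{eq:field}
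\begin{gathered}
\mathrm{Ric}_{\mu\nu}+2\nabla_\mu\nabla_\nu\varphi=\tfrac14H_{\mu\alpha\beta}H_\nu{}^{\alpha\beta},\qquad d(e^{-2\varphi}\star H)=0,\\
\mathrm{Scal}+4\Box\varphi-4|d\varphi|^2=\tfrac1{12}H_{\mu\alpha\beta}H^{\mu\alpha\beta}.
\end{gathered}
\end{equation}
We work in dimension eight. Taking the product with a flat 2-torus gives solutions of ten-dimensional supergravity.

Let $\bg_{\Kerr}$ be the Kerr metric of mass $\mathfrak m>0$ and angular momentum $\cJ$, with $|\cJ|\le\mathfrak m^2$, written in Weyl coordinates $(\tau,\rho,z,\phi)$. We regard $(\rho,z,\phi)$ as cylindrical coordinates on $\R^3$, with $z$-axis $\Gamma$ and $r=|x|$. The horizon corresponds to
\[
\cI=\{\rho=0,\ |z|\le\sigma\},\qquad \sigma=\sqrt{\mathfrak m^2-\cJ^2/\mathfrak m^2},
\]
and the sets $\Omega_\delta=\{x\mid \mathrm{dist}(x,\cI)\ge\delta\}$ exhaust the exterior as $\delta\to0$. Let $T^4_R=\R^4/2\pi R\,\mathbb Z^4$, with coordinates $y^1,\dots,y^4$. Then $\bg_{\Kerr}+|dy|^2$ solves \eqref{eq:field} with $\varphi=0$ and $H=0$. For a tensor $u$ on $\R\times\Omega_\delta\times T^4_R$ set
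\[
\|u\|_{q,\delta}=\sum_{i\le q}\sup\,(1+r)^{1+i}|\pa^iu|,
\]
computed in the Cartesian coordinates $(\tau,x,y)$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\mathfrak m>0$, $|\cJ|\le\mathfrak m^2$, $\delta>0$, $\varepsilon>0$, and $q\in\mathbb N$. For every sufficiently small $R>0$ there is a real analytic solution $(\bg,\varphi,H)$ of \eqref{eq:field} on a manifold $\R\times\Sigma^7$ with the following properties.

$\mathrm{(i)}$ The manifold $\Sigma$ has no boundary, and is the union of a compact set and $\Omega_\delta\times T^4_R$. The solution is invariant under $\R\times U(1)^5$, and is asymptotic to $\R^{3,1}\times T_R^4$.

$\mathrm{(ii)}$ The spacetime is globally hyperbolic and geodesically complete. It has no horizon: every point is joined to the asymptotic end by future and past directed timelike curves.

$\mathrm{(iii)}$ It holds that
\[
\big\|\bg-\bg_{\Kerr}-|dy|^2\big\|_{q,\delta}+\|\varphi\|_{q,\delta}+\|H\|_{q,\delta}<\varepsilon .
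\]
\end{thm}

The equations are invariant under constant rescaling of $(\bg,H)$. One may therefore fix the torus and the ratio $\cJ/\mathfrak m^2$, and conclude that all sufficiently massive Kerr black holes are approximated. The weight in the norm forces the mass to be close to $\mathfrak m$, and the $1/r$ terms of the scalar fields to be small. The flux $H$ cannot be dispensed with, since a vacuum solution satisfying (i) has zero Komar mass by Stokes' theorem.

We now recall the reduction to a harmonic map. Let $\ft=\R^5$ have basis $\pa_\phi,\pa_1,\dots,\pa_4$, and let $L_R$ be the lattice generated by $\pa_\phi,R\pa_1,\dots,R\pa_4$. Write $y^a$ for all five coordinates on $\ft/2\pi L_R$, and put $\vartheta^a=dy^a+A^ad\tau$. Consider fields of the form
\begin{equation}\label{eq:ansatz}
\begin{gathered}
\bg=f^{-1}\big(e^{2\gamma}(d\rho^2+dz^2)-\rho^2d\tau^2\big)+G_{ab}\vartheta^a\vartheta^b,\qquad e^{4\varphi}=f^{-1}\det G,\\
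H=d\big(\tfrac12B_{ab}\,\vartheta^a\wedge\vartheta^b+C_a\,d\tau\wedge dy^a\big),
\end{gathered}
\end{equation}
whose coefficients depend only on $(\rho,z)$. Set
\[
W=\ft\oplus\ft^*,\qquad V=\R e_+\oplus W\oplus\R e_- .
\]
Give $V$ the inner product of signature $(6,6)$ in which $\langle v+\xi,v'+\xi'\rangle=\xi(v')+\xi'(v)$ on $W$, while $e_\pm$ are null, orthogonal to $W$, and satisfy $\langle e_+,e_-\rangle=1$. Each $\psi\in W$ defines an isometry of $V$ by
\[
T_\psi e_+=e_++\psi-\tfrac12\langle\psi,\psi\rangle e_-,\qquad T_\psi w=w-\langle\psi,w\rangle e_-,\qquad T_\psi e_-=e_-,
\]
and $T_\psi T_{\psi'}=T_{\psi+\psi'}$.

A \emph{Witt basis} of $V$ is a basis $\epsilon_I$, $I=\pm1,\dots,\pm6$, with $\langle\epsilon_I,\epsilon_J\rangle=\delta_{I,-J}$. Let $X$ be the space of positive quadratic forms on $V$ for which some Witt basis is orthonormal, with the metric $\frac1{16}\tr(\Phi^{-1}d\Phi)^2$ and distance $d$. This is the nonpositively curved symmetric space $O(6,6)/O(6)\times O(6)$. Its points are uniquely expressed through $(f,G,B,\psi)$ as
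\begin{equation}\label{eq:Phi}
\begin{gathered}
\Phi\big(T_\psi(\alpha e_++w+\beta e_-)\big)=f\alpha^2+M(w)+f^{-1}\beta^2,\\
M(v+\xi)=G(v)+G^{-1}(\xi+\iota_vB).
\end{gathered}
\end{equation}
The action of \eqref{eq:field} may be reduced on the torus \cite{MS}, and the vector fields dualized to the potential $\psi$ \cite{Sen}. The resulting 3-dimensional Lagrangian is
\[
\mathrm{Scal}-\tfrac14|d\ln f|^2-\tfrac18\tr(M^{-1}dM)^2-\tfrac1{2f}M(d\psi)=\mathrm{Scal}-2|d\Phi|^2 .
\]
We use this in the following standard form \cite{BMG,Sen}. Suppose that $\Phi:\R^3\setminus\Gamma\to X$ is axisymmetric and harmonic, that is $\mathrm{div}(\Phi^{-1}\nabla\Phi)=0$. Then the equations
\begin{equation}\label{eq:quad}
\begin{gathered}
\gamma_\rho=\rho\big(|\Phi_\rho|^2-|\Phi_z|^2\big),\qquad \gamma_z=2\rho\,\Phi_\rho\cdot\Phi_z,\\
\langle d\cA,w\rangle=\rho f^{-1}M(*d\psi,w)\quad\text{for all }w\in W
\end{gathered}
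\end{equation}
for $\gamma$ and $\cA=A^a\pa_a+C_ady^a$ are integrable, and \eqref{eq:ansatz} solves \eqref{eq:field} where $\rho>0$. Here $*$ is the Hodge star of the half plane.

Next we prescribe the singularities. Fix $\sigma>0$ and $\cJ$. A \emph{label} is either a null 2-plane in $V$ or the zero subspace. A \emph{rod data set} consists of junction points $-\sigma=z_1<\dots<z_{K+1}=\sigma$, which divide $\Gamma$ into rods $\Gamma_0,\dots,\Gamma_{K+1}$, and a label $\Pi_l$ for each rod. We always require
\[
\Pi_0=\spn\{e_+,\pa_\phi\},\qquad \Pi_{K+1}=T_{8\cJ d\phi}\,\Pi_0 .
\]
Any two labels are spanned by members of a common Witt basis. In such a basis, the \emph{weight} of a label $\Pi$ is the diagonal matrix $m$ with $m_I=1$ if $\epsilon_I\in\Pi$, $m_I=-1$ if $\epsilon_{-I}\in\Pi$, and $m_I=0$ otherwise. For $z_*\in\Gamma$ put
\[
s=\big(|x-z_*|-(z-z_*)\big)^{1/2},\qquad t=\big(|x-z_*|+(z-z_*)\big)^{1/2}.
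\]
Then $\rho=st$, and $s$, $t$ vanish on the axis above and below $z_*$ respectively. If $m$ and $n$ are the weights of the labels just above and just below $z_*$, the harmonic map $\diag(s^{2m_I}t^{2n_I})$ is called a \emph{model} at $z_*$. At infinity we use the flat solutions $\Psi_-$ and $\Psi_+$. Both have $f=\rho^2$, $G=\rho^2d\phi^2+|dy|^2$, and $B=0$, while $\psi=0$ and $\psi=8\cJ d\phi$ respectively.

An axisymmetric harmonic map $\Phi$ \emph{realizes} the rod data if it is at bounded distance from a model near each point of $\Gamma$, and $d(\Phi,\Psi_\pm)\to0$ as $r\to\infty$ in $\{\pm z\ge0\}$. The subextreme Kerr map $\Phi_{\Kerr}$ is an example, with $K=1$ and $\Pi_1=0$. In terms of the $\mathbb H^2$-valued map $(u,v)$ of \cite{HKWX}, with $v=0$ on $\Gamma_0$, it has $f=G_{\phi\phi}=e^{-2u}$, $\psi=2v\,d\phi$, and $B=0$.

A \emph{chain} is a rod data set in which every label is a plane, and consecutive planes are orthogonal and meet in a line, together with a choice of nonzero bivectors $N_l\in\Lambda^2\Pi_l$. We require $N_0=e_+\wedge\pa_\phi$ and $N_{K+1}=T_{8\cJ d\phi}N_0$. The chain is \emph{$R$-admissible} if at each junction
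\begin{equation}\label{eq:adm}
N_{l-1}=T_\psi(e_+\wedge w),\qquad N_l=T_\psi(e_+\wedge w')
\end{equation}
for some $\psi,w,w'\in W$, where the $\ft$-components $v_{l-1},v_l$ of $w,w'$ are part of a basis of $L_R$. The vector $v_l$ depends only on $N_l$, and generates the circle that shrinks on $\Gamma_l$. For any chain define
\begin{equation}\label{eq:b}
\bb_l=\lim_{\rho\to0}\ln\frac{\rho e^\gamma}{\|N_l\|_\Phi}\quad\text{on the interior of }\Gamma_l .
\end{equation}
In the admissible case this turns out to be the logarithmic angle defect.

\begin{thm}\label{thm:reg}
$\mathrm{(i)}$ Every rod data set is realized by a unique harmonic map.

$\mathrm{(ii)}$ For a chain, $\gamma$ may be normalized so that $\gamma-\ln\rho\to0$ at infinity. Each $\bb_l$ is then a finite constant, and $\bb_0=\bb_{K+1}=0$. For fixed junction points, the $\bb_l$ and the values of $\Phi$ depend continuously on $N_1,\dots,N_K$.

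$\mathrm{(iii)}$ If the chain is $R$-admissible and every $\bb_l$ vanishes, then \eqref{eq:ansatz} extends to an analytic solution with properties $\mathrm{(i)}$ and $\mathrm{(ii)}$ of Theorem \ref{thm:main}.
\end{thm}

The next result shows that a horizon rod is a limit of axis rods. Two null planes are called \emph{opposite} if $\langle\cdot,\cdot\rangle$ pairs them nondegenerately. We write
\[
d_\delta(\Phi,\Phi')=\sup_{\Omega_\delta\setminus\Gamma}(1+r)\,d(\Phi,\Phi').
\]

\begin{thm}\label{thm:conv}
Let $\Pi^+$ and $\Pi^-$ be opposite null planes, and divide $\cI$ into $2k$ equal cells. Let $\Phi_k$ realize a rod data set whose labels on successive cells are alternately $\Pi^+$ and $\Pi^-$, except on a finite union of intervals $E_k$. If $|E_k|\to0$, then $d_\delta(\Phi_k,\Phi_{\Kerr})\to0$ for every $\delta>0$.
\end{thm}

The proof of Theorem \ref{thm:main} may now be outlined. We construct a chain to which Theorem \ref{thm:conv} applies. It is not admissible, but it is a limit of $R$-admissible chains as $R\to0$. The approximating chains can be arranged so that each bivector $N_l$ carries its own flux parameter, which in the limit changes only its length. The harmonic map sees the planes $\Pi_l$ but not these lengths, whereas $\bb_l$ depends on the length of $N_l$ logarithmically. Thus the equations $\bb_l=0$ decouple in the limit, and can be solved for small $R$.

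The paper is organized as follows. Section \ref{sec3} treats existence and comparison of the harmonic maps. Their regularity is established in Section \ref{sec4}, where Theorem \ref{thm:reg} is proved. Section \ref{sec5} contains the proof of Theorem \ref{thm:conv}. The conical singularities are removed, and Theorem \ref{thm:main} is proved, in Section \ref{sec6}.

\section{Existence and Comparison of Singular Harmonic Maps}\label{sec3}

In this section we construct the harmonic maps and estimate the distance between them, following the method of Weinstein \cite{Wei96}. Three standard facts about harmonic maps into $X$ will be used. The distance between two of them is subharmonic \cite{SY}. The Dirichlet problem on a smooth bounded domain has a unique solution \cite{Ham}. Finally, a bound on the image gives interior bounds for all derivatives \cite{Cheng}. Recall also that $\Gamma$ is a polar set, so that a subharmonic function which is locally bounded above extends across it.

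\begin{lem}\label{lem:models}
Two models at $z_*$ with the same labels are at bounded distance near $z_*$. The bound is uniform when their Witt bases vary in a compact set.
\end{lem}

\begin{proof}
The spans of $\{\epsilon_I\mid m_I\ge1\}$ and $\{\epsilon_I\mid m_I\ge0\}$ are the label and its orthogonal complement, and likewise for $n$. Hence a vector of the second basis with weights $(m_J,n_J)$ is a combination of those $\epsilon_I$ with $m_I\ge m_J$ and $n_I\ge n_J$. For $s,t\le1$ its length in the first model is therefore at most $Cs^{m_J}t^{n_J}$. The same holds with the bases exchanged, so the two quadratic forms are comparable.
\end{proof}

Given a rod data set, let $\Psi_l$ be a model at $z_l$. Let $U_l$ be a slab in the ball $\{r<3\sigma\}$ whose closure contains no junction except $z_l$, chosen so that these slabs cover the ball. Let $U_\pm=\{r>2\sigma,\ \pm z>-3r/4\}$, and let $i,j$ range over the indices $l$ and $\pm$. On $U_+\cap U_-$ we have $d(\Psi_+,\Psi_-)\le C\rho^{-2}$. Together with Lemma \ref{lem:models}, this gives a constant $\Lambda$ such that
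\begin{equation}\label{eq:overlap}
d(\Psi_i,\Psi_j)\le\mu:=\Lambda(1+r^2)^{-1}\quad\text{on }U_i\cap U_j\setminus\Gamma .
\end{equation}

\begin{prop}\label{prop:exist}
There is a unique harmonic map $\Phi$ realizing the rod data. It satisfies $d(\Phi,\Psi_i)\le C\Lambda(1+r)^{-1}$ on $U_i\setminus\Gamma$, where $C$ depends only on the sets $U_i$.
\end{prop}

\begin{proof}
Choose smooth axisymmetric functions $0\le\chi_i\le1$, supported in $U_i$ and homogeneous of degree zero for large $r$, with $\max_i\chi_i=1$. For a map $\Phi$ set
\[
D(x)=\max\big\{d(\Phi,\Psi_i)-\mu(1-\chi_i)\mid x\in U_i\big\}.
\]
By \eqref{eq:overlap}, an index with $\chi_i(x)=0$ may be omitted from the maximum. So near any point, $D$ is the maximum of a fixed finite family of functions. If $\Phi$ is harmonic it follows that $\Delta D\ge-h$, where
\[
h=\max_i|\Delta(\mu(1-\chi_i))|\le C\Lambda(1+r)^{-4}.
\]
The Newtonian potential $P$ of $h$ satisfies $0\le P\le C\Lambda(1+r)^{-1}$.

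Let $\Psi$ be the center of mass in $X$ of the $\Psi_i$ with weights $\chi_i$, so that $d(\Psi,\Psi_i)\le\mu$ on $U_i$. Exhaust $\R^3\setminus\Gamma$ by smooth bounded axisymmetric domains, and solve the Dirichlet problem on each with boundary values $\Psi$. The solutions are axisymmetric by uniqueness. Since $(1+r^2)^{-1/2}$ is superharmonic, the maximum principle gives $D\le P+\Lambda(1+r^2)^{-1/2}$. As $d(\Phi,\Psi_i)\le D+\mu$, a subsequence converges to a map with the stated bound.

The distance between two maps realizing the same data is subharmonic, bounded, and tends to zero at infinity. It therefore vanishes.
\end{proof}

For a finite union of compact intervals $E\subset\Gamma$, let
\[
V_E(x)=\frac12\int_E\frac{dz'}{|x-z'|}.
\]
Near a point $z_*$, this potential equals $-\ln s$, $-\ln t$, or $-\ln s-\ln t$ up to a bounded function, according as $E$ contains a short interval above $z_*$, below $z_*$, or both.

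\begin{lem}\label{lem:compare}
Let $\Phi,\Phi'$ be harmonic on $U\setminus\Gamma$, where $U$ is open, and at bounded distance from models near each point of $U\cap\Gamma$. If their labels agree outside $E$, then $d(\Phi,\Phi')-2V_E$ extends to a subharmonic function on $U$.
\end{lem}

\begin{proof}
Replacing a weight $m$ by zero moves a model through a distance at most $|\ln s|$, and similarly for $n$ and $t$. Do this, for both maps, on those sides of $z_*$ that lie in $E$. The resulting models have the same labels, so Lemma \ref{lem:models} gives $d(\Phi,\Phi')\le2V_E+O(1)$ near $z_*$.
\end{proof}

\begin{cor}\label{cor:weighted}
Any two maps realizing rod data satisfy $d(\Phi,\Phi')\le2V_\cI$. If $\Phi_i$ and $\Phi$ are such maps and $\Phi_i\to\Phi$ pointwise off $\Gamma$, then $d_\delta(\Phi_i,\Phi)\to0$ for every $\delta>0$.
\end{cor}

\begin{proof}
The first claim follows from Lemma \ref{lem:compare} and the maximum principle. The functions $d(\Phi_i,\Phi)$ are thus subharmonic and locally uniformly bounded on $\R^3\setminus\cI$. By the mean value inequality they tend to zero locally uniformly there. Outside a large ball, compare them with multiples of $1/r$.
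\end{proof}

\section{Regularity at Axes and Corners}\label{sec4}

The regularity theory of \cite{LT,Wei90} is written for rank one targets, so we give a direct argument for $X$. It uses the classical relation between the axisymmetric equations and the self-dual Yang-Mills equations \cite{Witten}. The first lemma is a removable singularity theorem of a known type, compare \cite{BS}. We include a short proof.

\begin{lem}\label{lem:hym}
Let $\mathcal B\subset\mathbb C^2$ be a ball and $Z=\{\zeta_1\zeta_2=0\}$. Let $\cH$ be a smooth positive Hermitian $12\times12$ matrix function on $\mathcal B\setminus Z$, with $\cH$ and $\cH^{-1}$ bounded, satisfying
\begin{equation}\label{eq:hym}
\pa_{\bar\zeta_1}(\cH^{-1}\pa_{\zeta_1}\cH)+\pa_{\bar\zeta_2}(\cH^{-1}\pa_{\zeta_2}\cH)=0 .
\end{equation}

$\mathrm{(i)}$ Then $\cH$ extends real analytically to $\mathcal B$.

$\mathrm{(ii)}$ If $\mathcal B'\Subset\mathcal B$ and $\cH'$ is a solution sufficiently close to $\cH$ in $C^0(\mathcal B)$, then $\|\cH'-\cH\|_{C^q(\mathcal B')}\le C\|\cH'-\cH\|_{C^0(\mathcal B)}$. The constants depend on $\cH$ only through its bounds and modulus of continuity.
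\end{lem}

\begin{proof}
For smooth solutions, a modulus of continuity controls all interior derivatives. Indeed, \eqref{eq:hym} gives $|\Delta\cH|\le C|\nabla\cH|^2$. On a ball where $\cH$ has oscillation $\omega$, let $S$ be the supremum of $|\nabla\cH|$ times the distance to the boundary. The gradient estimate for Poisson's equation yields $S\le C(\omega/\lambda+\lambda S^2)$ for all $0<\lambda\le\frac12$. If $S>4C\omega$, the choice $\lambda=2C\omega/S$ is contradictory for small $\omega$. So $S\le4C\omega$, and Schauder estimates control the higher derivatives. The difference of two solutions then satisfies a linear elliptic system with controlled coefficients, which gives (ii) for smooth solutions.

By Donaldson \cite{Don}, \eqref{eq:hym} has a smooth solution on a ball for any smooth positive boundary values. Moreover, $\varrho(\cH,\cH')=\tr(\cH^{-1}\cH')+\tr(\cH'^{-1}\cH)-24$ is subharmonic for any two solutions. On a slightly smaller ball, approximate the boundary values of $\cH$ almost everywhere by smooth ones with the same bounds, and let $\cH_i$ be the corresponding solutions. Since $Z$ is polar, the bounded function $\varrho(\cH_i,\cH)$ is at most the Poisson integral of its boundary values. Hence $\cH_i$ converges locally uniformly to an extension of $\cH$. By the first paragraph the convergence is smooth. Analyticity follows from ellipticity.
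\end{proof}

Let $z_*$ be a junction of a chain, and fix a Witt basis with weights $m,n$ for the two adjacent planes. Then $\tr m^2=\tr n^2=4$ and $\tr mn=2$. In the coordinates $(s,t)$ the half plane is a quadrant. We keep its interior, the origin, and the two open rods adjacent to $z_*$. Let $\cE$ be the ring of real analytic functions of $(s^2,t^2)$ on this set, and $\cE^+$ its positive elements.

\begin{prop}\label{prop:corner}
We have $\Phi_{IJ}=s^{m_I+m_J}t^{n_I+n_J}\Theta_{IJ}$, where $\Theta$ is positive definite up to the boundary and
\begin{equation}\label{eq:Theta}
\Theta_{IJ}\in s^{|m_I-m_J|}t^{|n_I-n_J|}\cE .
\end{equation}
The function $g=\gamma-\ln\rho+\frac12\ln(s^2+t^2)$ belongs to $\cE$. The limit \eqref{eq:b} exists and is constant on each of the two rods.
\end{prop}

\begin{proof}
The harmonic map equation is $d(\rho*\Phi^{-1}d\Phi)=0$, which is conformally invariant in the half plane. With $\zeta_1=se^{i\theta^1}$ and $\zeta_2=te^{i\theta^2}$, it says that $\Phi(s,t)$ satisfies \eqref{eq:hym}. Write
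\[
\Phi=P^*\cH P,\qquad P=\diag(\zeta_1^{m_I}\zeta_2^{n_I}).
\]
Since $P$ is holomorphic off $Z$, the matrix $\cH$ satisfies \eqref{eq:hym} as well. It is locally bounded along with its inverse, and so is analytic by Lemma \ref{lem:hym}. Now
\[
\cH_{IJ}=\Theta_{IJ}\,e^{i(m_I-m_J)\theta^1+i(n_I-n_J)\theta^2},
\]
and expanding in power series gives \eqref{eq:Theta}.

The matrices $\frac s2\Phi^{-1}\Phi_s$ and $\frac t2\Phi^{-1}\Phi_t$ are conjugated by $P$ to
\[
Y_1=m+\zeta_1\cH^{-1}\pa_{\zeta_1}\cH,\qquad Y_2=n+\zeta_2\cH^{-1}\pa_{\zeta_2}\cH .
\]
Therefore $s^2|\Phi_s|^2=\frac14\tr Y_1^2\in1+s^2\cE$, and similarly $t^2|\Phi_t|^2\in1+t^2\cE$. Also $Q=2st\,\Phi_s\cdot\Phi_t=\frac12\tr Y_1Y_2\in\cE$, with $Q(0,0)=1$. In these coordinates \eqref{eq:quad} reads $s\gamma_s+t\gamma_t=Q$ and $\gamma_s/s-\gamma_t/t=|\Phi_s|^2-|\Phi_t|^2$. Hence
\[
sg_s+tg_t=Q-1,\qquad g_s/s-g_t/t\in\cE .
\]
Away from the origin we may solve for $g_s/s$ and $g_t/t$, which shows that $g$ is analytic in $(s^2,t^2)$ there. Near the origin, the first equation gives
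\[
g=\int_0^1\big(Q(\lambda s,\lambda t)-1\big)\frac{d\lambda}\lambda+g_0,
\]
with $g_0$ homogeneous of degree zero. Then $\pa_sg_0/s-\pa_tg_0/t$ is bounded and homogeneous of degree $-2$, so it vanishes. Thus $g_0$ is constant and $g\in\cE$.

On the edge $s=0$, the matrix $\Theta$ is block diagonal with respect to $m$. Let $\Theta_\pm$ be the blocks with $m=\pm1$. Because $\Theta\in X$, we have $\det\Theta_+\det\Theta_-=1$ there. It follows that on this edge
\[
tg_t=Q-1=\tfrac t4\pa_t\ln\frac{\det\Theta_+}{\det\Theta_-}=\tfrac t2\pa_t\ln\det\Theta_+ .
\]
If $N$ is the wedge product of the two basis vectors with $m_I=1$, then $\|N\|_\Phi^2=s^4t^2\det\Theta_+$. So $\ln(\rho e^\gamma/\|N\|_\Phi)$ tends to $g-\frac12\ln\det\Theta_+$, which is constant. The other edge is treated in the same way.
\end{proof}

For an $R$-admissible chain, let $\Sigma$ be the product of the closed half plane with $\ft/2\pi L_R$, with the circle generated by $v_l$ collapsed over $\Gamma_l$. This is a manifold without boundary. Near a junction, take $2\pi$-periodic coordinates $\theta^1,\dots,\theta^5$ dual to a basis of $L_R$ whose first two members generate the circles collapsing at $s=0$ and $t=0$. Then $(\zeta_1,\zeta_2,\theta^3,\theta^4,\theta^5)$ is a chart.

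\begin{prop}\label{prop:smooth}
For an $R$-admissible chain, $\bb_l$ is the logarithmic angle defect on $\Gamma_l$. If all $\bb_l$ vanish, then $(\bg,\varphi,H)$ extends analytically to $\R\times\Sigma$, with $\bg$ Lorentzian and $\rho^2/f>0$.
\end{prop}

\begin{proof}
Composing $\Phi$ with $T_\psi$, or with the isometry $v+\xi\mapsto v+\xi+\iota_vB_0$ for a constant 2-form $B_0$, does not change $(\bg,\varphi,H)$. The vectors $w,w'$ in \eqref{eq:adm} are null and orthogonal, and their $\ft$-components are independent. So by such isometries we may arrange that the two bivectors are $e_+\wedge\pa_{\theta^1}$ and $e_+\wedge\pa_{\theta^2}$.

Use the Witt basis $e_\pm$, $\pa_{\theta^a}$, $d\theta^a$. Let $m_a,n_a\in\{0,1\}$ be the weights of $\pa_{\theta^a}$, and let $I,J$ now run over the basis of $W$. By \eqref{eq:Phi},
\begin{gather*}
f^{-1}=\Phi(e_-),\qquad \langle\psi,w\rangle=f\,\Phi(e_-,w),\qquad M=\Phi|_W-f^{-1}\langle\psi,\cdot\rangle^2,\\
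G^{ab}=M(d\theta^a,d\theta^b),\qquad B_{ab}=M(\pa_{\theta^a},d\theta^c)\,G_{cb}.
\end{gather*}
Matrices of the form \eqref{eq:Theta} are closed under products and inverses. Writing $\psi=\psi^J\epsilon_J$, we obtain
\begin{equation}\label{eq:orders}
\begin{gathered}
f,\ \det G\in s^2t^2\cE^+,\qquad \psi^J\in s^{2-2m_J}t^{2-2n_J}\cE,\\
M_{IJ}\in s^{2\max(m_I,m_J)}t^{2\max(n_I,n_J)}\cE,\\
G_{ab}\in s^{2\max(m_a,m_b)}t^{2\max(n_a,n_b)}\cE,\qquad B_{ab}\in s^{2m_a+2m_b}t^{2n_a+2n_b}\cE .
\end{gathered}
\end{equation}
In particular $\varphi\in\cE$ and $\rho^2/f\in\cE^+$.

Next, \eqref{eq:quad} gives $\pa_s\langle\cA,\epsilon_I\rangle=\pm\rho f^{-1}M_{IJ}\pa_t\psi^J$. Here $\pa_t\psi^J$ lies in $s^{2-2m_J}t^{1-2n_J}\cE$ if $n_J\le0$, and in $s^{2-2m_J}t\,\cE$ if $n_J=1$. Counting powers shows that $\pa_s\langle\cA,\epsilon_I\rangle\in s\cE$, and that it lies in $st^2\cE$ when $n_I=1$. The same holds with $s$ and $t$ exchanged. Hence $A^a,C_a\in\cE$, and after subtracting constants from the $C_a$,
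\begin{equation}\label{eq:C}
C_1\in s^2\cE,\qquad C_2\in t^2\cE .
\end{equation}
The forms $s^2\vartheta^1$ and $t^2\vartheta^2$ are analytic in the chart. By \eqref{eq:orders} and \eqref{eq:C}, so is the 2-form in \eqref{eq:ansatz}, and therefore so is $H$.

The base part of $\bg$ is $e^{2\lambda}(ds^2+dt^2)$, where $e^{2\lambda}=e^{2g}s^2t^2/f\in\cE^+$. The determinant of $\Phi$ on $\spn\{e_-,d\theta^1\}$ is $G^{11}/f$. As $s\to0$ we have $\det\Theta_+\det\Theta_-\to1$ and $G^{11}G_{11}\to1$, so that $\|e_+\wedge\pa_{\theta^1}\|_\Phi^2/(fG_{11})\to1$. On this edge, then,
\[
e^{\bb_l}=\lim_{s\to0}\frac{\rho e^\gamma}{\sqrt{fG_{11}}}=\lim_{s\to0}\frac{se^\lambda}{\sqrt{G_{11}}},
\]
which is $2\pi$ times the ratio of radius to circumference. If $\bb_l=0$ then $G_{11}-s^2e^{2\lambda}\in s^4\cE$, and
\begin{equation}\label{eq:cart}
e^{2\lambda}ds^2+G_{11}(\vartheta^1)^2=e^{2\lambda}|d\zeta_1+iA^1\zeta_1d\tau|^2+\frac{G_{11}-s^2e^{2\lambda}}{s^4}(s^2\vartheta^1)^2
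\end{equation}
is analytic. The same applies to the other edge. The remaining terms of $\bg$ are analytic by \eqref{eq:orders}. Nondegeneracy follows from the positivity of $\Theta$ and of $\rho^2/f$.
\end{proof}

These arguments are local. Near an interior point of a rod labeled by a plane, powers of $t$ are harmless and the second label plays no role. In particular, the conclusions hold along $\Gamma_0$ and $\Gamma_{K+1}$ for every rod data set.

\begin{prop}\label{prop:exterior}
Let $\Phi$ realize a rod data set.

$\mathrm{(i)}$ The constants of integration may be chosen so that $\gamma-\ln\rho$ and $A$ tend to zero at infinity. Then $\bb_0=\bb_{K+1}=0$, and the fields differ from the flat solution by tensors with finite $\|\cdot\|_{q,\delta}$-norm.

$\mathrm{(ii)}$ Given $q$ and $\delta$, there are $\eta_0,C>0$ with the following property. If $\Phi'$ realizes another rod data set and $\eta=d_{\delta/2}(\Phi,\Phi')\le\eta_0$, then the fields of $\Phi$ and $\Phi'$ differ by at most $C\eta$ in $\|\cdot\|_{q,\delta}$.
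\end{prop}

\begin{proof}
Consider first a region of unit size away from $\cI$. The coefficients in \eqref{eq:orders}, together with $d\cA$ and $d(\gamma-\ln\rho)$, are obtained from $\cH$ by three kinds of operation: algebraic ones, differentiation, and division by powers of $s$ or $t$ that divide the function concerned. Each operation is locally Lipschitz in the $C^q$ norms, with a finite loss of derivatives. By Lemma \ref{lem:hym}(ii), two maps at small distance $\eta$ give values of these quantities that differ by $O(\eta)$ in every $C^q$ norm.

Now let $m$ be the weight of $\Pi_0$, and consider the dilation $\Phi\mapsto\lambda^{-m}\Phi(\lambda x)\lambda^{-m}$. It fixes $\Psi_-$, and it corresponds to a homothety of spacetime that rescales $(\tau,x,y)$ by $\lambda$. Near the upper axis we first compose with $T_{8\cJ d\phi}$, which turns $\Psi_+$ into $\Psi_-$. By Proposition \ref{prop:exist}, on $r\sim1$ the dilated map is within $O(1/\lambda)$ of $\Psi_-$.

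Apply the first paragraph and scale back. This gives
\[
d(\gamma-\ln\rho)=O(r^{-2}),\qquad dA^i=O(r^{-2}),\qquad dA^\phi=O(r^{-3}),
\]
with corresponding decay for derivatives. So these functions have limits at infinity, which we set to zero. The constants $\bb_0$ and $\bb_{K+1}$ equal their limits at infinity, and hence vanish. The remaining Cartesian components are then estimated from \eqref{eq:orders}, \eqref{eq:C}, and \eqref{eq:cart}. This proves (i).

For (ii), apply the same argument to $\Phi$ and $\Phi'$, whose distance on $r\sim\lambda$ is $O(\eta/\lambda)$. The differences of $\gamma$ and of $A$ are found by integrating from infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Part (i) is Proposition \ref{prop:exist}. Apart from continuity, (ii) follows from Propositions \ref{prop:corner} and \ref{prop:exterior}.

Suppose that a sequence of chains converges to a chain, and let $\Phi_i$ and $\Phi$ be their harmonic maps. At each junction, the two planes span a null 3-plane and meet in a line, and both of these vary continuously. We may therefore choose the Witt bases to converge. By Lemma \ref{lem:models}, the constant $\Lambda$ in \eqref{eq:overlap} is uniform. Proposition \ref{prop:exist} then shows that every subsequential limit of $\Phi_i$ realizes the limit data. Hence $\Phi_i\to\Phi$ off $\Gamma$.

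On $U_l$, write each map as a matrix in its own Witt basis. The distances between these matrices and that of $\Phi$ are subharmonic, uniformly bounded, and tend to zero off $\Gamma$. So they tend to zero locally uniformly. By Lemma \ref{lem:hym}(ii), the matrices $\cH$ converge smoothly, and so do the differentials of the functions $g$ away from the junctions. The condition $\bb_0=0$ fixes the additive constant in $\gamma$. It follows that each $\bb_l$ converges.

For (iii), Propositions \ref{prop:smooth} and \ref{prop:exterior} give an analytic solution with property (i) of Theorem \ref{thm:main}. The slices $\tau=\mathrm{const}$ are complete, and the lapse $\rho/\sqrt f$ lies between two positive constants. The functions $A^a$ and the length of the shift $A^a\pa_a$ are bounded. Thus causal curves have bounded speed with respect to $\tau$, and the slices are Cauchy surfaces.

Along a geodesic $c$, the quantities $\bg(\dot c,\pa_\tau)$ and $\bg(\dot c,\pa_a)$ are constant. Hence $\rho^2f^{-1}\dot\tau=-\bg(\dot c,\pa_\tau-A^a\pa_a)$ is bounded. Since $\bg(\dot c,\dot c)$ is constant, the spatial velocity is bounded too, and $c$ is complete. Finally, $\pa_\tau-A^a\pa_a$ is everywhere timelike and projects to zero in the half plane. So any path in the half plane, traversed slowly enough, lifts to future and past directed timelike curves.
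\end{proof}

\section{Convergence to the Kerr Harmonic Map}\label{sec5}

In this section we prove that alternating singularities cancel in the limit. The key point is that the limit map is bounded near the interior of $\cI$. This is precisely the condition that characterizes a horizon rod.

\begin{proof}[Proof of Theorem \ref{thm:conv}]
By Corollary \ref{cor:weighted} we have $d(\Phi_k,\Phi_{\Kerr})\le2V_\cI$. So every subsequence has a further subsequence that converges off $\Gamma$ to a harmonic map $\Phi_\infty$. By the same corollary, it suffices to show that $\Phi_\infty=\Phi_{\Kerr}$.

Since the planes are opposite, there is a Witt basis in which $\Pi^+$ has weight $m$ and $\Pi^-$ has weight $-m$. Let $I_0,\dots,I_{2k-1}$ be the cells, and set
\[
u_k=\sum_{i=0}^{2k-1}(-1)^iV_{I_i},\qquad \widehat\Psi_k=\diag(e^{-2m_Iu_k}).
\]
Then $\widehat\Psi_k$ is harmonic, and its labels on the cells are alternately $\Pi^+$ and $\Pi^-$. If $o\in X$ is the identity matrix in this basis, then $d(\widehat\Psi_k,o)=|u_k|\le V_\cI$. Moreover $u_k\to0$ and $V_{E_k}\to0$ pointwise off $\Gamma$.

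Take a ball $\mathcal B$ centered at an interior point of $\cI$, whose closure contains neither endpoint. By Lemma \ref{lem:compare},
\[
h_k=d(\Phi_k,\widehat\Psi_k)-2V_{E_k}
\]
is subharmonic on $\mathcal B$. As $\Phi_{\Kerr}$ is bounded on $\mathcal B$, the triangle inequality gives $h_k\le3V_\cI+C$. The right-hand side is integrable and independent of $k$. By the mean value inequality, $h_k\le C'$ on $\frac12\mathcal B$ uniformly in $k$. Therefore
\[
d(\Phi_k,o)\le C'+2V_{E_k}+|u_k|\quad\text{on }\tfrac12\mathcal B\setminus\Gamma,
\]
and in the limit $d(\Phi_\infty,o)\le C'$ there.

Thus $h=d(\Phi_\infty,\Phi_{\Kerr})$ satisfies $h\le2V_\cI$, and is locally bounded away from the two endpoints of $\cI$. Let $E\subset\cI$ consist of two short intervals containing these endpoints. Near the endpoints $V_\cI-V_E$ is bounded, so $h-2V_E$ is locally bounded above on all of $\R^3$. It is subharmonic and tends to zero at infinity, whence $h\le2V_E$. Shrinking $E$ gives $h=0$.
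\end{proof}

\section{Removal of Conical Singularities}\label{sec6}

In this section we construct admissible chains with one free flux parameter for each bounded rod, and solve the equations $\bb_l=0$. We use repeatedly that for a null vector $w\in W$,
\begin{equation}\label{eq:slide}
T_{\psi+\lambda w}(e_+\wedge w)=T_\psi(e_+\wedge w)\quad\text{for all }\lambda\in\R .
\end{equation}
So the vector $\psi$ in \eqref{eq:adm} may differ at the two ends of a rod by any multiple of $w$.

\subsection{Construction of the chains}
There are two building blocks. Given $\psi\in W$ and a parameter $\nu>0$, a \emph{base rod} at $\psi$ is a rod with bivector
\begin{equation}\label{eq:base}
T_\psi(e_+\wedge w_0),\qquad w_0=R\pa_3+\nu\,dy^1 .
\end{equation}
Next let $h=\varsigma\pa_1+c\,d\phi$, where $\varsigma=\pm1$ and $c\in\R$. Given parameters $\nu_1,\nu_2,\nu_3>0$, set
\begin{gather*}
\lambda=\Big(\frac{\nu_2}{\nu_1\nu_3R}\Big)^{1/2},\qquad w_1=R\pa_2+\nu_1dy^4,\qquad w_3=R\pa_2+\nu_3d\phi,\\
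w_2=\varsigma R\big(h+\lambda(w_3-w_1)\big).
\end{gather*}
A \emph{transfer} from $\psi$ to $\psi+h$ consists of three consecutive rods with bivectors
\begin{equation}\label{eq:transfer}
T_\psi(e_+\wedge w_1),\qquad T_{\psi+\lambda w_1}(e_+\wedge w_2),\qquad T_{\psi+h}(e_+\wedge w_3).
\end{equation}

Fix $k\ge1$. For $0\le i<2k$ let $\psi_i=0$ if $i$ is even and $\psi_i=\pa_1$ if $i$ is odd, and let $\psi_{2k}=8\cJ d\phi$. Between $\Gamma_0$ and $\Gamma_{K+1}$ place base rods at $\psi_0,\dots,\psi_{2k}$, with a transfer from $\psi_i$ to $\psi_{i+1}$ between consecutive ones. This gives $K=8k+1$ bounded rods, each with its own parameter. We collect the parameters in a vector $\boldsymbol\nu\in(0,\infty)^K$ and call the resulting data $\mathcal C(\boldsymbol\nu,R)$. The junction points are arbitrary for now, but fixed.

\begin{lem}\label{lem:chain}
For $R>0$, $\mathcal C(\boldsymbol\nu,R)$ is an $R$-admissible chain. It extends continuously in $(\boldsymbol\nu,R)$ to $R=0$. The limit is a chain with $N_l=\nu_lN_l^0$ for $1\le l\le K$, where the $N_l^0$ do not depend on $\boldsymbol\nu$.
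\end{lem}

\begin{proof}
The vectors $w_1,w_2,w_3,h$ lie in the null subspace $\spn\{\pa_1,\pa_2,dy^4,d\phi\}$. The vector $w_0$ is null, and is orthogonal to $w_1$, $w_3$, and $\pa_\phi$. The four vectors
\[
\psi,\qquad \psi+\lambda w_1,\qquad \psi+h+\lambda w_3,\qquad \psi+h
\]
have successive differences $\lambda w_1$, $\varsigma R^{-1}w_2$, and $-\lambda w_3$. By \eqref{eq:slide}, they may serve as the vectors $\psi$ in \eqref{eq:adm} at the four junctions of a transfer. At the first and last junctions of the chain we use $\psi_0$ and $\psi_{2k}$. The $\ft$-components along the whole chain are
\[
\pa_\phi;\quad R\pa_3,\ R\pa_2,\ R\pa_1,\ R\pa_2,\ R\pa_3,\ \dots,\ R\pa_3;\quad\pa_\phi .
\]
Consecutive ones are part of a basis of $L_R$, so the data form an $R$-admissible chain.

The middle bivector in \eqref{eq:transfer} equals
\[
\varsigma\,T_\psi\Big(\sqrt R\,(e_++\lambda w_1)\wedge\sqrt R\,(e_++h+\lambda w_3)\Big),
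\]
and $\sqrt R\lambda$ does not depend on $R$. So \eqref{eq:base} and \eqref{eq:transfer} extend continuously to $R=0$, where they become
\begin{gather*}
\nu\,T_\psi(e_+\wedge dy^1),\qquad \nu_1T_\psi(e_+\wedge dy^4),\\
\varsigma\nu_2T_\psi(dy^4\wedge d\phi),\qquad \nu_3T_\psi\big((e_++h)\wedge d\phi\big).
\end{gather*}
Among these four, consecutive planes are orthogonal and meet in a line. The last of them is $\nu_3T_{\psi+h}(e_+\wedge d\phi)$, so the same holds at its junction with the next base rod. It also holds at the two ends, since $dy^1(\pa_\phi)=0$.
\end{proof}

\subsection{Balancing}
By Lemma \ref{lem:chain}, the planes of $\mathcal C(\boldsymbol\nu,0)$ do not depend on $\boldsymbol\nu$. Neither, then, does its harmonic map, which we denote by $\Phi^0$.

\begin{prop}\label{prop:balance}
For all sufficiently small $R>0$ there is a $\boldsymbol\nu(R)$ such that every $\bb_l$ vanishes for $\mathcal C(\boldsymbol\nu(R),R)$. The corresponding harmonic maps satisfy $d_\delta(\Phi^R,\Phi^0)\to0$ as $R\to0$, for every $\delta>0$.
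\end{prop}

\begin{proof}
Put $\beta_l=\ln\nu_l$, and let $\bb(\beta,R)\in\R^K$ be the vector of the numbers \eqref{eq:b} on the bounded rods. It is continuous on $\R^K\times[0,\infty)$ by Theorem \ref{thm:reg}(ii) and Lemma \ref{lem:chain}. When $R=0$, the map $\Phi^0$ and the function $\gamma$ are independent of $\beta$, while $N_l=e^{\beta_l}N_l^0$. Hence
\[
\bb(\beta,0)=\beta^*-\beta
\]
for a fixed $\beta^*\in\R^K$. By uniform continuity, for small $R$ the map $\beta\mapsto\beta+\bb(\beta,R)$ sends the cube $\beta^*+[-1,1]^K$ into itself. Brouwer's theorem provides a fixed point, at which $\bb=0$.

The fixed points remain in a compact set. So $\Phi^R\to\Phi^0$ off $\Gamma$ by Theorem \ref{thm:reg}(ii), and Corollary \ref{cor:weighted} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $|\cJ|<\mathfrak m^2$. Divide $\cI$ into $2k$ equal cells $I_0,\dots,I_{2k-1}$. Place the base rod at $\psi_i$ and the transfer following it in $I_i$, and include the final base rod in the last cell. Choose the junction points so that the transfers and the final base rod form a set $E_k$ of total length at most $1/k$.

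Outside $E_k$, the labels of $\mathcal C(\boldsymbol\nu,0)$ on the cells are alternately
\[
\Pi^+=\spn\{e_+,\,dy^1\},\qquad \Pi^-=T_{\pa_1}\Pi^+=\spn\{e_++\pa_1,\ dy^1-e_-\}.
\]
The pairing between these two bases is $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, so the planes are opposite.

By Proposition \ref{prop:exterior}(ii) there is an $\eta>0$ such that $d_{\delta/2}(\Phi,\Phi_{\Kerr})<\eta$ implies estimate (iii) of the theorem. Theorem \ref{thm:conv} allows us to fix $k$ so that $d_{\delta/2}(\Phi^0,\Phi_{\Kerr})<\eta/2$. For all sufficiently small $R$, Proposition \ref{prop:balance} then gives an $R$-admissible chain with every $\bb_l=0$ and $d_{\delta/2}(\Phi^R,\Phi_{\Kerr})<\eta$. Its fields satisfy (iii), and they have properties (i) and (ii) by Theorem \ref{thm:reg}(iii).

Now let $|\cJ|=\mathfrak m^2$, so that $\Omega_\delta=\{r\ge\delta\}$. The Kerr metric is explicit in Weyl coordinates. On this set it depends continuously on the angular momentum in the norm $\|\cdot\|_{q,\delta}$, up to and including the extreme value. Choose a subextreme Kerr metric within $\varepsilon/2$ of the extreme one and with $\sigma<\delta/2$. Then apply the first case to it, with $\delta/2$ and $\varepsilon/2$ in place of $\delta$ and $\varepsilon$.
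\end{proof}

\begin{rem}
The junction points in Proposition \ref{prop:balance} are arbitrary, so the construction has an unbounded number of free parameters as $k\to\infty$. The two semi-infinite rods carry the same labels as those of Kerr. By \eqref{eq:orders}, the electric and magnetic potentials therefore have no jump between them, and the solitons have no net gauge charge. The circles generated by $\pa_1,\pa_2,\pa_3$ bound discs in $\Sigma$. As for other Kaluza-Klein bubbles, fermions would have to be antiperiodic around them.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AKK} A. Alaee, M. Khuri, H. Kunduri, \emph{Existence and uniqueness of stationary solutions in 5-dimensional minimal supergravity}, Math. Res. Lett. 29 (2022).

\bibitem{BH1} I. Bah, P. Heidmann, \emph{Bubble bag end: a bubbly resolution of curvature singularity}, J. High Energy Phys. (2021).

\bibitem{BH2} I. Bah, P. Heidmann, \emph{Geometric resolution of Schwarzschild horizon}, Phys. Rev. D 109 (2024).

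\bibitem{BHW} I. Bah, P. Heidmann, P. Weck, \emph{Schwarzschild-like topological solitons}, J. High Energy Phys. (2022).

\bibitem{BS} S. Bando, Y.-T. Siu, \emph{Stable sheaves and Einstein-Hermitian metrics}, in Geometry and Analysis on Complex Manifolds, World Scientific, 1994.

\bibitem{Super} I. Bena, S. Giusto, E. Martinec, R. Russo, M. Shigemori, D. Turton, N. Warner, \emph{Smooth horizonless geometries deep inside the black-hole regime}, Phys. Rev. Lett. 117 (2016).

\bibitem{BW} I. Bena, N. Warner, \emph{Bubbling supertubes and foaming black holes}, Phys. Rev. D 74 (2006).

\bibitem{BMG} P. Breitenlohner, D. Maison, G. Gibbons, \emph{4-dimensional black holes from Kaluza-Klein theories}, Comm. Math. Phys. 120 (1988).

\bibitem{CHP} S. Chakraborty, P. Heidmann, G. Patashuri, \emph{Generating rotation in a snap}, arXiv:2605.15258.

\bibitem{Cheng} S.-Y. Cheng, \emph{Liouville theorem for harmonic maps}, Proc. Sympos. Pure Math. 36 (1980).

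\bibitem{Don} S. Donaldson, \emph{Boundary value problems for Yang-Mills fields}, J. Geom. Phys. 8 (1992).

\bibitem{DH} R. Dulac, P. Heidmann, \emph{Building the blocks of Schwarzschild}, J. High Energy Phys. (2024).

\bibitem{GW} G. Gibbons, N. Warner, \emph{Global structure of five-dimensional fuzzballs}, Class. Quantum Grav. 31 (2014).

\bibitem{Ham} R. Hamilton, \emph{Harmonic Maps of Manifolds with Boundary}, Lecture Notes in Math. 471, Springer, 1975.

\bibitem{HKWX} Q. Han, M. Khuri, G. Weinstein, J. Xiong, \emph{Asymptotic analysis of harmonic maps with prescribed singularities}, arXiv:2212.14826.

\bibitem{HKWX2} Q. Han, M. Khuri, G. Weinstein, J. Xiong, \emph{Kerr black hole uniqueness}, arXiv:2608.23325.

\bibitem{JMRT} V. Jejjala, O. Madden, S. Ross, G. Titchener, \emph{Nonsupersymmetric smooth geometries and D1-D5-P bound states}, Phys. Rev. D 71 (2005).

\bibitem{KWY} M. Khuri, G. Weinstein, S. Yamada, \emph{Stationary vacuum black holes in 5 dimensions}, Comm. Partial Differential Equations 43 (2018).

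\bibitem{LS} M. Li, S. Sun, \emph{Gravitational instantons and harmonic maps}, arXiv:2507.15284.

\bibitem{LT} Y. Li, G. Tian, \emph{Regularity of harmonic maps with prescribed singularities}, Comm. Math. Phys. 149 (1992).

\bibitem{MS} J. Maharana, J. Schwarz, \emph{Noncompact symmetries in string theory}, Nuclear Phys. B 390 (1993).

\bibitem{Mathur} S. Mathur, \emph{The fuzzball proposal for black holes: an elementary review}, Fortschr. Phys. 53 (2005).

\bibitem{SY} R. Schoen, S.-T. Yau, \emph{Compact group actions and the topology of manifolds with nonpositive curvature}, Topology 18 (1979).

\bibitem{Sen} A. Sen, \emph{Strong-weak coupling duality in three-dimensional string theory}, Nuclear Phys. B 434 (1995).

\bibitem{Wei90} G. Weinstein, \emph{On rotating black holes in equilibrium in general relativity}, Comm. Pure Appl. Math. 43 (1990).

\bibitem{Wei96} G. Weinstein, \emph{Harmonic maps with prescribed singularities into Hadamard manifolds}, Math. Res. Lett. 3 (1996).

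\bibitem{Witten} L. Witten, \emph{Static axially symmetric solutions of self-dual $SU(2)$ gauge fields in Euclidean four-dimensional space}, Phys. Rev. D 19 (1979).

\end{thebibliography}

\end{document}
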